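\documentclass[11pt]{article}
\usepackage{fullpage,times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\sval}{\mathrm{sval}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\acc}{\mathrm{acc}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Solve}{\mathrm{Solve}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{algo}[theorem]{Algorithm}

\title{Solving Every CSP over Johnson Graphs by Sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider constraint satisfaction problems (CSPs) whose variables are the $\ell$-element subsets of a ground set. The basic example is Unique-Games over a Johnson graph, where Bafna and Minzer showed how to satisfy a constant fraction of the constraints of an affine instance of constant value. Their constant tends to $0$ with the noise rate of the graph, and they argued that this is unavoidable.

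We show that for fixed $\ell$ and a fixed alphabet $\Sigma$, \emph{every} CSP over a Johnson graph can be solved to within any additive error $\eps$, at \emph{every} noise rate, in time linear in the number of vertices. This follows from a general sampling theorem: if each constraint involves only subsets of $k$ ground elements, then a random set of $\poly(k,\log|\Sigma|,1/\eps)$ elements determines the optimum up to $\eps$. For $\ell=1$ such results form the classical theory of dense CSPs. For $\ell\geq 2$ the previous general bounds we know of are iterated exponentials.

The sampling theorem also answers a question in property testing. Any tester for a property of dense graphs or hypergraphs, even a nondeterministic one, can be converted into a distance estimator with only a polynomial loss. For graphs, the loss was of tower type in the theorem of Fischer and Newman, and was later reduced to a double exponential.
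\end{abstract}

\section{Introduction}

\subsection{Unique-Games and the Constraint Graph}
Which graphs can carry hard constraint satisfaction problems? This question has been studied most closely for Khot's Unique-Games problem~\cite{Khot}.

\begin{definition}
A $2$-CSP instance $\Psi$ is a graph together with a finite alphabet $\Sigma$ and a relation $\Phi_{uv}\subseteq\Sigma\times\Sigma$ for each edge $(u,v)$. The value $\val_\Psi(X)$ of a labeling $X$ of the vertices is the fraction of edges with $(X(u),X(v))\in\Phi_{uv}$, and $\val(\Psi)=\max_X\val_\Psi(X)$. The instance is a \emph{Unique-Games} (UG) instance if each relation is the graph of a permutation. It is \emph{affine} if $\Sigma=\mathbb{Z}_q$ and each permutation is a shift.
\end{definition}

The $2$-to-$2$ Games Theorem~\cite{KMS17,DKKMS,KMS18} implies that UG instances of value close to $1/2$ are NP-hard to tell from instances of value close to $0$. A recent preprint~\cite{OpenAI} raises the completeness to $1-\eps$, as Khot conjectured. On the other hand, nearly satisfiable instances are easy on expanders~\cite{AKKSTV}, and affine ones are easy on certifiable small-set expanders~\cite{BBKSS}. One would like to know which feature of the constraint graph separates these cases.

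\subsection{Unique-Games over Johnson Graphs}
Both hardness proofs use smooth parallel repetition, in which a vertex is a long list of equations and an edge changes a small fraction of the list. The standard model for this step is the Johnson graph.

\begin{definition}
For $1\leq t\leq\ell$ and $n\geq\ell+t$, the Johnson graph $J(n,\ell,t)$ has vertex set $\binom{[n]}{\ell}$, and $A,B$ are adjacent when $|A\cap B|=\ell-t$. Its \emph{noise rate} is $\alpha=t/\ell$.
\end{definition}

As in PCP constructions, we regard $\ell$ as an arbitrarily large constant and let $n$ grow. The graph has $n-1$ eigenvalues close to $1-\alpha$, so for small $\alpha$ algorithms based on threshold rank~\cite{ABS,BRS} take exponential time in $n$. Bafna, Barak, Kothari, Schramm and Steurer~\cite{BBKSS} nevertheless gave a polynomial time algorithm for nearly satisfiable affine UG on it, whose output has value depending on $\ell$. Bafna and Minzer~\cite{BM} removed this dependence. Given an affine instance of value $c$, they find an assignment of value $\delta(c,\alpha)>0$, in time polynomial in $n$ with an exponent that depends on the other parameters.

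The quantity $\delta(c,\alpha)$ is much smaller than $c$, and it tends to $0$ with $\alpha$. In~\cite{BM} it is argued informally that this decay is necessary: Johnson graphs should be easy for UG when they are globally hypercontractive, which is when $\alpha=\Omega(1)$, and hard in the smooth regime, say $\alpha=1/\sqrt{\ell}$.

\subsection{Our Results}
We show that there is no such transition. The constraints need not be affine or unique either, and the optimum itself can be approached. Throughout, $|\Sigma|\geq 2$, $\eps\in(0,1/2)$ and $\log=\log_2$. In running times, a query to the input or to a table has unit cost.

\begin{theorem}\label{thm:johnson}
For every $\ell$ there is $C$ such that the following holds for all $1\leq t\leq\ell$. Let $\Psi$ be any $2$-CSP instance over $J(n,\ell,t)$, and put $D=\lceil(\log|\Sigma|/\eps)^{C}\rceil$.
\begin{enumerate}
\item A randomized algorithm running in time $2^{D}n^{\ell}$ finds an assignment of expected value at least $\val(\Psi)-\eps$. A deterministic algorithm achieves this value in time $n^{D}$.
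\item The level-$D$ Sherali--Adams linear program for $\Psi$ has value at most $\val(\Psi)+\eps$.
\end{enumerate}
\end{theorem}

Thus Max-Cut, Unique-Games, $2$-to-$2$ games and Label Cover all have additive approximation schemes over Johnson graphs. We derive Theorem~\ref{thm:johnson} from a statement that allows constraints of any arity. For a set $W$, let $\binom{W}{\leq\ell}$ be the family of its subsets of size at most $\ell$.

\begin{definition}\label{def:instance}
Let $1\leq\ell\leq k\leq n$. An \emph{$(\ell,k)$-instance} $\Psi$ over a ground set $V$ of size $n$ specifies, for each $W\in\binom{V}{k}$, an arbitrary payoff function $P_W\colon\Sigma^{\binom{W}{\leq\ell}}\to[0,1]$. An assignment is a map $X\colon\binom{V}{\leq\ell}\to\Sigma$, and
\[
\val_\Psi(X)=\E_{W}\big[P_W(X|_W)\big],\qquad \val(\Psi)=\max_X\val_\Psi(X),
\]
where $X|_W$ is the restriction of $X$ to the subsets of $W$. For $U\subseteq V$ with $|U|\geq k$, the instance $\Psi[U]$ has ground set $U$ and the same payoff functions.
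\end{definition}

The following is our main result.

\begin{theorem}[Sampling theorem]\label{thm:main}
For every $\ell$ there is $C$ such that the following holds. Let $\Psi$ be an $(\ell,k)$-instance over $n$ elements, and put $D=\lceil(k\log|\Sigma|/\eps)^{C}\rceil$.
\begin{enumerate}
\item If $D\leq s\leq n$ and $U$ is a uniformly random set of $s$ elements, then
\[
\val(\Psi)\leq\E_U\big[\val(\Psi[U])\big]\leq\val(\Psi)+\eps,
\]
and $|\val(\Psi[U])-\val(\Psi)|\leq 2\eps$ with probability at least $1-\eps$.
\item A randomized algorithm running in time $2^{D}n^{\ell}$ finds an assignment of expected value at least $\val(\Psi)-\eps$. A deterministic algorithm achieves this value in time $n^{D}$.
\end{enumerate}
\end{theorem}

The proof gives $C=O(\ell^2\cdot\ell!)$. We next give two consequences that depend on $D$ being polynomial. The first uses the dependence on $\eps$, and shows how many edges must be deleted from a Johnson graph before it can carry hard instances. The \emph{density} of a subgraph is the fraction of the edges that it retains.

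\begin{theorem}\label{thm:density}
Fix $1\leq t\leq\ell$, an alphabet $\Sigma$, and $\eps,\gamma\in(0,1/2)$.
\begin{enumerate}
\item Given a $2$-CSP instance $\Psi$ over a subgraph of $J(n,\ell,t)$ of density $p$, one can find an assignment of value at least $\val(\Psi)-\eps$ in time $n^{\poly(1/p)}$.
\item Any $2$-CSP instance over a simple graph can be transformed in polynomial time into an instance of the same value, using the same relations, over a subgraph of some $J(n,\ell,t)$ of density at least $n^{-\gamma}$.
\end{enumerate}
\end{theorem}

The second consequence uses the dependence on $k$, and concerns property testing. The distance between two maps defined on $\binom{[n]}{r}$ is the fraction of $r$-sets on which they differ. We identify $r$-uniform hypergraphs with maps into $\{0,1\}$.

\begin{definition}
Let $\mathcal{Q}$ be a nonempty set of maps $X\colon\binom{[n]}{r}\to\Sigma$, and let $r\leq k\leq n$. A \emph{$(k,\gamma)$-tester} for $\mathcal{Q}$ is a randomized algorithm that sees a uniformly random $k$-set $W$ together with $X|_W$. It accepts with probability at least $2/3$ if $X\in\mathcal{Q}$, and with probability at most $1/3$ if $\dist(X,\mathcal{Q})>\gamma$.
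\end{definition}

For isomorphism-invariant properties, a tester making $q$ arbitrary queries can be put in this form with $k=O(rq)$, by the argument of~\cite{GT}.

\begin{theorem}\label{thm:testing}
For every $r$ there is $C$ such that the following holds. Suppose that $\mathcal{Q}$ has a $(k,\gamma)$-tester. Let $\pi\colon\Sigma\to\{0,1\}$ and $\mathcal{P}=\{\pi\circ X : X\in\mathcal{Q}\}$. Then there is an algorithm that inspects an $r$-uniform hypergraph $G$ on at most $(k\log|\Sigma|/\eps)^{C}$ random vertices, and with probability at least $1-\eps$ outputs $\dist(G,\mathcal{P})$ up to an additive error of $\gamma+\eps$.
\end{theorem}

When $\pi$ is the identity, this says that testing and distance estimation are polynomially equivalent. Fischer and Newman~\cite{FN} proved that testable graph properties are estimable, with a tower-type loss, and the qualitative statement for hypergraphs is in~\cite{JKKO}. Whether a polynomial loss is possible is the question studied by Gishboliner, Kushnir and Shapira~\cite{GKS}. They obtained a doubly exponential loss in general and an exponential loss for hereditary properties, and these are the best previous bounds we know of.

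For general $\pi$, the property $\mathcal{P}$ is called nondeterministically testable. Lov\'asz and Vesztergombi~\cite{LV} showed that such graph properties are testable. Explicit bounds, all of them iterated exponentials, were given in~\cite{GS,KM14} for graphs and in~\cite{KM15} for hypergraphs. From these works one can also deduce the first item of Theorem~\ref{thm:main} with \emph{some} $D$ independent of $n$. We do not claim that qualitative statement as new, although we have not seen it applied to Unique-Games.

\subsubsection*{An Interpretation of Our Results}
Theorem~\ref{thm:johnson} shows that the hardness created by smooth parallel repetition cannot be attributed to the Johnson graph, or to its lack of global hypercontractivity. In the reductions, an equation is replaced only by one that shares a variable with it. This keeps a polynomially small fraction of the edges of the Johnson graph, and Theorem~\ref{thm:density} shows that such sparsity is essential. At density $n^{-o(1)}$, no $2$-CSP is NP-hard to approximate within an additive constant unless the Exponential Time Hypothesis fails. At density $n^{-\gamma}$, every hardness result for general graphs applies. Neither statement depends on the noise rate.

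Our results have three limits. The parameter $\ell$ is fixed. We do not treat the Grassmann graph or high dimensional expanders, for which~\cite{BM} also give algorithms. We do not settle the Small-Set Expansion Hypothesis~\cite{RS}, which was a second motivation in~\cite{BM}.

\subsection{Techniques: Sampling Inside the Links}

\subsubsection{Earlier Approaches}
The algorithms of~\cite{BBKSS,BM} compare two solutions of an affine instance. The level sets of their difference expand poorly, so one of them is dense among the vertices containing some $r$ fixed elements, and rounding takes place there. Here $r$ grows as $\alpha$ shrinks, and the loss grows with $r$. For general constraints, two good solutions need not be related in this way.

We start instead from the theory of dense CSPs~\cite{AKK,GGR,FK,AFKK}, which is the case $\ell=1$ of Definition~\ref{def:instance}. The difficulty in a sampling theorem is overfitting. A fixed assignment has an atypical value on a sample of size $s$ with probability $\exp(-\Omega(\eps^2s/k^2))$, but the sample has about $|\Sigma|^{\binom{s}{\ell}}$ assignments. For $\ell=1$ one observes that the best label of an element can be guessed from the labels of a few others, so that only a few assignments matter. For $\ell\geq2$ an element belongs to unboundedly many variables, and labeling them well is an optimization problem of its own.

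\subsubsection{Our Approach: Replacing the Value of a Link by Its Sampled Value}
Divide the ground set into many parts, so that almost every constraint meets each part at most once. Consider one part, and fix the labels $Z$ of all variables that avoid it. What remains splits into a separate problem for each element $x$ of the part, which we call the \emph{link} of $x$. Its variables are indexed by sets of size at most $\ell-1$. We would like a few random elements $x$ to reveal the average optimum of the links, for all $Z$ simultaneously. However, the number of choices of $Z$ is unbounded, and the optimum of a link depends on all of $Z$.

By induction on $\ell$, the optimum of a link is close to its expected optimum on a small random sample $\tau$. For each fixed $\tau$, the sampled optimum depends on boundedly many labels of $Z$, and \emph{these are the same labels for every $x$}. So we can take a union bound for each $\tau$ separately, and average over $\tau$ afterwards. The resulting bound involves only the logarithm of the number of local labelings, and hence each level of the induction costs a polynomial. We use no regularity lemma and no semidefinite programming.

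Several ingredients are familiar from the case $\ell=1$. Processing one part at a time goes back to~\cite{GGR}. A second, smaller sample is used in~\cite{AFKK}, and~\cite{AIM} subsample free games with many players. Bounding the complexity of an average of simple functions by that of its terms is the idea behind the margin bound of~\cite{SFBL}. Our contribution is the recursion through links, in which the sampling theorem for $\ell-1$ supplies the simple functions needed for $\ell$.

\subsection{Open Problems}
Our argument uses the fact that each variable either contains a given element or does not involve it. Linear dependencies destroy this structure.

\begin{problem}
Does every $2$-CSP over the Grassmann graph of $\ell$-dimensional subspaces of $\mathbb{F}_2^n$ have a polynomial time additive approximation scheme?
\end{problem}

When $\ell$ grows with $n$, one approaches the question of Unique-Games on the hypercube~\cite{AKKT}.

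\begin{problem}
Can the sample size in Theorem~\ref{thm:main} be made polynomial in $\ell$ as well?
\end{problem}

\section{Preliminaries}

\paragraph{Notations.} Expectations over finite sets are uniform. We write $\ln$ for the natural logarithm.

\subsection{Two Probabilistic Facts}

\begin{fact}\label{fact:max}
Let $f_1,\ldots,f_R\colon\Omega\to[0,1]$, where $R\geq2$, and let $x_1,\ldots,x_m\in\Omega$ be independent and uniform. Then
\[
\E\Big[\max_{a\in[R]}\Big(\frac1m\sum_{u=1}^m f_a(x_u)-\E_x[f_a(x)]\Big)\Big]\leq\sqrt{\frac{\ln R}{2m}}.
\]
\end{fact}
\begin{proof}
Let $\Delta_a$ be the $a$-th difference. Hoeffding's lemma gives $\E[e^{\lambda\Delta_a}]\leq e^{\lambda^2/(8m)}$. By Jensen's inequality, $\E[\max_a\Delta_a]\leq(\ln R)/\lambda+\lambda/(8m)$ for all $\lambda>0$. Take $\lambda=\sqrt{8m\ln R}$.
\end{proof}

\begin{fact}\label{fact:azuma}
Suppose that $f\colon\binom{V}{s}\to\mathbb{R}$ changes by at most $k/s$ when one element of its argument is replaced. Then for a uniformly random $U\in\binom{V}{s}$ and every $a>0$,
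\[
\Pr\big[|f(U)-\E[f]|\geq a\big]\leq 2\exp\big(-a^2s/(2k^2)\big).
\]
\end{fact}
\begin{proof}
Reveal the elements of $U$ one at a time. If $y,y'$ are two possible values of the next element, the transposition of $y$ and $y'$ couples the two conditional distributions of $U$ so that the sets differ by at most one replacement. Hence the increments of the Doob martingale are bounded by $k/s$, and Azuma's inequality applies.
\end{proof}

\subsection{Partite Instances, Samples and Links}

\begin{definition}[Partite instance]
Let $j\geq-1$ and $d\geq0$. A \emph{partite instance $\Pi$ of order $j$} has disjoint nonempty finite \emph{parts} $\Omega_1,\ldots,\Omega_d$. A \emph{face} is a subset of their union with at most one element in each part, and a \emph{transversal} is a face of size $d$. The \emph{variables} are the faces of size at most $j$. Each transversal $\omega$ has a payoff function $P_\omega\colon\Sigma^{\binom{\omega}{\leq j}}\to[0,1]$. For an assignment $Y$ of labels in $\Sigma$ to the variables,
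\[
\val_\Pi(Y)=\E_\omega\big[P_\omega(Y|_\omega)\big],\qquad\val(\Pi)=\max_Y\val_\Pi(Y).
\]
\end{definition}

An instance of order $0$ has the single variable $\emptyset$. An instance of order $-1$ has no variables, so its payoffs are constants and its only assignment is the empty one.

\begin{definition}[Pull-backs and samples]
Let $S_1,\ldots,S_d$ be disjoint nonempty finite sets, and let $\sigma$ map each $S_i$ into $\Omega_i$. Then $\sigma$ maps each transversal $\omega$ of $S_1,\ldots,S_d$ bijectively onto a transversal $\sigma(\omega)$ of $\Pi$. The \emph{pull-back} $\Pi^\sigma$ is the instance of order $j$ with parts $S_1,\ldots,S_d$ in which $\omega$ has payoff function $P_{\sigma(\omega)}$, read through this bijection.

An \emph{$m$-sample} is a uniformly random such map $\sigma$ with $|S_1|=\cdots=|S_d|=m$. The \emph{sampled value} of $\Pi$ is $\sval_m(\Pi)=\E_\sigma[\val(\Pi^\sigma)]$.
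\end{definition}

Distinct faces of $\Pi^\sigma$ are distinct variables even if they have the same image. An assignment $Y$ of $\Pi$ gives the assignment $Y\circ\sigma$ of $\Pi^\sigma$, which labels $F$ by $Y(\sigma(F))$.

\begin{fact}\label{fact:easy}
For every assignment $Y$ of $\Pi$ and every $m$, an $m$-sample satisfies $\E_\sigma[\val_{\Pi^\sigma}(Y\circ\sigma)]=\val_\Pi(Y)$. In particular, $\val(\Pi)\leq\sval_m(\Pi)$.
\end{fact}
\begin{proof}
For each fixed $\omega$, the transversal $\sigma(\omega)$ is uniformly distributed.
\end{proof}

\begin{definition}[Links]
Let $\Pi$ have order $j\geq0$, and fix a part $\Omega_i$. A \emph{background} for $\Omega_i$ is an assignment $Z$ to the variables disjoint from $\Omega_i$. For $x\in\Omega_i$, the \emph{link} $\Pi_{x,Z}$ is the following instance of order $j-1$ on the other $d-1$ parts. Its variable $F$ stands for the variable $F\cup\{x\}$ of $\Pi$. The payoff function of its transversal $\omega$ is $P_{\omega\cup\{x\}}$, with the labels of the subsets of $\omega$ fixed according to $Z$.
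\end{definition}

No variable contains two elements of $\Omega_i$. Therefore an assignment $Y$ of $\Pi$ amounts to a background $Z$ together with an arbitrary assignment $Y_x$ of each link, where $Y_x(F)=Y(F\cup\{x\})$. Moreover,
\begin{equation}\label{eq:link}
\val_\Pi(Y)=\E_{x\in\Omega_i}\big[\val_{\Pi_{x,Z}}(Y_x)\big].
\end{equation}

\section{Solving Partite Instances}\label{sec:partite}
Fix an integer $T\geq2$, which bounds the number of parts, and a number $\theta\in(0,1)$. Put $b=\lceil\theta^{-2}\ln|\Sigma|\rceil$. Define sample sizes and errors by $m_{-1}=1$, $\eta_{-1}=0$ and
\begin{equation}\label{eq:params}
m_j=b\,(Tm_{j-1})^{j},\qquad \eta_j=T(\theta+\eta_{j-1})\qquad(j\geq0).
\end{equation}
Then $Tm_j=(Tb)^{a_j}$, where $a_0=1$ and $a_j=1+ja_{j-1}$. Since $a_j/j!=\sum_{u\leq j}1/u!<3$, for $j\geq 0$ we have
\begin{equation}\label{eq:bounds}
Tm_j\leq(Tb)^{3\cdot j!},\qquad \eta_j=\theta(T+T^2+\cdots+T^{j+1})\leq2\theta T^{j+1}.
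\end{equation}

\subsection{The Algorithm}

\paragraph{High level description of the algorithm.}
We replace each part by a sample and solve the small instance exactly. We then restore the parts one at a time. When a part is restored, we keep the current background, discard all other labels, and solve the link of each element of that part recursively.

\begin{algo}[$\Solve_j$]\label{alg}~\\
\textbf{Input:} A partite instance $\Pi$ of order $j$ with parts $\Omega_1,\ldots,\Omega_d$, where $d\leq T$.\\
\textbf{Output:} An assignment of $\Pi$.
\begin{enumerate}
\item If $j=-1$, return the empty assignment.
\item Draw an $m_j$-sample $\sigma$, defined on sets $S_1,\ldots,S_d$. For $0\leq i\leq d$, let $\Pi^{(i)}$ be the pull-back of $\Pi$ to the parts $\Omega_1,\ldots,\Omega_i,S_{i+1},\ldots,S_d$, along the identity on the first $i$ parts and along $\sigma$ on the others. Thus $\Pi^{(0)}=\Pi^\sigma$ and $\Pi^{(d)}=\Pi$.
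\item Find an optimal assignment $Y^{(0)}$ of $\Pi^{(0)}$ by exhaustive search.
\item For $i=1,\ldots,d$:
\begin{enumerate}
\item Let $Z_i$ be the restriction of $Y^{(i-1)}$ to the variables disjoint from $S_i$. This is a background for $\Omega_i$ in $\Pi^{(i)}$.
\item For each $x\in\Omega_i$, run $\Solve_{j-1}$ on the link $\Pi^{(i)}_{x,Z_i}$, using fresh randomness.
\item Let $Y^{(i)}$ be the assignment of $\Pi^{(i)}$ formed by $Z_i$ and these outputs.
\end{enumerate}
\item Return $Y^{(d)}$.
\end{enumerate}
\end{algo}

\subsection{Analysis of Algorithm~\ref{alg}}

\subsubsection{A Lemma to be Proven Later}
The background $Z_i$ is chosen after the sample of $\Omega_i$ has been seen. We therefore need a bound that holds for all backgrounds at once. The following lemma, proved in Section~\ref{sec:uniform}, gives such a bound with no dependence on the sizes of the parts.

\begin{lemma}\label{lem:uniform}
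Let $\Gamma$ be a partite instance of order $j\geq0$ with at most $T$ parts, and let $\Omega$ be one of them. Let $m,m'\geq1$. For $x\in\Omega$ and a background $Z$ for $\Omega$, put $h(x,Z)=\sval_{m'}(\Gamma_{x,Z})$. If $x_1,\ldots,x_m\in\Omega$ are independent and uniform, then
\[
\E_{x_1,\ldots,x_m}\Big[\max_Z\Big(\frac1m\sum_{u=1}^mh(x_u,Z)-\E_{x\in\Omega}[h(x,Z)]\Big)\Big]\leq\sqrt{\frac{(Tm')^{j}\ln|\Sigma|}{2m}}.
\]
\end{lemma}

\subsubsection{The Analysis}
We compare the output of the algorithm with the sampled value rather than with the value. This makes the induction work, and it bounds the sampled value at the same time.

\begin{theorem}\label{thm:partite}
Let $\Pi$ be a partite instance of order $j\geq-1$ with at most $T$ parts. The output $Y$ of $\Solve_j$ on $\Pi$ satisfies
\[
\E[\val_\Pi(Y)]\geq\sval_{m_j}(\Pi)-\eta_j.
\]
\end{theorem}
\begin{proof}
We use induction on $j$. For $j=-1$ each instance has only one assignment, and Fact~\ref{fact:easy} gives equality.

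Let $j\geq0$, and put $v_i=\E[\val_{\Pi^{(i)}}(Y^{(i)})]$. Then $v_0=\sval_{m_j}(\Pi)$ and $v_d=\E[\val_\Pi(Y)]$. By~\eqref{eq:params} and $d\leq T$, it suffices to prove
\begin{equation}\label{eq:step}
v_i\geq v_{i-1}-\theta-\eta_{j-1}\qquad(1\leq i\leq d).
\end{equation}
Fix $i$ and write $m=m_j$. Let $x_1,\ldots,x_m\in\Omega_i$ be the images under $\sigma$ of the elements of $S_i$, and put
\[
h(x,Z)=\sval_{m_{j-1}}\big(\Pi^{(i)}_{x,Z}\big).
\]
We prove~\eqref{eq:step} in three steps.

\paragraph{The value before restoring $\Omega_i$.}
Under the background $Z_i$, the link of the $u$-th element of $S_i$ in $\Pi^{(i-1)}$ is exactly $\Pi^{(i)}_{x_u,Z_i}$. By~\eqref{eq:link} and Fact~\ref{fact:easy},
\begin{equation}\label{eq:before}
v_{i-1}\leq\E\Big[\frac1m\sum_{u=1}^m\val\big(\Pi^{(i)}_{x_u,Z_i}\big)\Big]\leq\E\Big[\frac1m\sum_{u=1}^mh(x_u,Z_i)\Big].
\end{equation}

\paragraph{Passing from the sample to the whole part.}
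Condition on the restriction of $\sigma$ to $S_{i+1},\ldots,S_d$. This determines $\Pi^{(i)}$ and $h$, and leaves $x_1,\ldots,x_m$ independent and uniform. Apply Lemma~\ref{lem:uniform} with $\Gamma=\Pi^{(i)}$ and $m'=m_{j-1}$. By~\eqref{eq:params}, its right hand side is $\sqrt{\ln|\Sigma|/(2b)}\leq\theta$. The lemma bounds the maximum over all backgrounds, so it applies to $Z_i$ however $Z_i$ depends on the sample. Removing the conditioning, we get
\begin{equation}\label{eq:middle}
\E\Big[\frac1m\sum_{u=1}^mh(x_u,Z_i)\Big]\leq\E\Big[\E_{x\in\Omega_i}[h(x,Z_i)]\Big]+\theta.
\end{equation}

\paragraph{The value after restoring $\Omega_i$.}
Condition on all random choices made before the recursive calls of iteration $i$. By the induction hypothesis, the call for $x$ returns an assignment of $\Pi^{(i)}_{x,Z_i}$ of expected value at least $h(x,Z_i)-\eta_{j-1}$. By~\eqref{eq:link},
\begin{equation}\label{eq:after}
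v_i\geq\E\Big[\E_{x\in\Omega_i}[h(x,Z_i)]\Big]-\eta_{j-1}.
\end{equation}
Together, \eqref{eq:before}, \eqref{eq:middle} and~\eqref{eq:after} give~\eqref{eq:step}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:uniform}: One Sample Serves All Backgrounds}\label{sec:uniform}
Let $\tau$ be an $m'$-sample of the parts of $\Gamma$ other than $\Omega$, independent of $x_1,\ldots,x_m$. Extend $\tau$ by the identity on $\Omega$, and consider the pull-back $\Gamma^\tau$. It has at most $(T-1)m'$ elements outside $\Omega$, so at most $(1+(T-1)m')^j\leq(Tm')^j$ of its variables are disjoint from $\Omega$. One of them is $\emptyset$. Hence the set $\mathcal{Z}$ of backgrounds for $\Omega$ in $\Gamma^\tau$ satisfies
\[
2\leq|\mathcal{Z}|\leq|\Sigma|^{(Tm')^j}.
\]
For $z\in\mathcal{Z}$ define $f_{\tau,z}\colon\Omega\to[0,1]$ by $f_{\tau,z}(x)=\val\big((\Gamma^\tau)_{x,z}\big)$.

Let $Z$ be a background for $\Omega$ in $\Gamma$. The instances $(\Gamma_{x,Z})^\tau$ and $(\Gamma^\tau)_{x,Z\circ\tau}$ coincide. Indeed, in both of them the payoff function of a transversal $\omega$ is $P_{\tau(\omega)\cup\{x\}}$, with the subsets of $\tau(\omega)$ labeled by $Z$. Therefore
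\[
h(x,Z)=\E_\tau\big[f_{\tau,Z\circ\tau}(x)\big]\qquad\text{for all $x$ and $Z$}.
\]
A maximum of averages is at most the average of the maxima, so for all $x_1,\ldots,x_m$,
\[
\max_Z\Big(\frac1m\sum_{u=1}^mh(x_u,Z)-\E_x[h(x,Z)]\Big)
\leq\E_\tau\Big[\max_{z\in\mathcal{Z}}\Big(\frac1m\sum_{u=1}^mf_{\tau,z}(x_u)-\E_x[f_{\tau,z}(x)]\Big)\Big].
\]
Take the expectation over $x_1,\ldots,x_m$ and exchange it with the expectation over $\tau$. For each fixed $\tau$, Fact~\ref{fact:max} bounds the inner expectation by $\sqrt{\ln|\mathcal{Z}|/(2m)}$. This proves the lemma. \qed

\subsection{Running Time and Derandomization}

\begin{lemma}\label{lem:time}
Let $\ell\geq1$ and $M=Tm_\ell$. Let $\Pi$ have order $\ell$ and at most $T$ parts, each of size at most $n$, where $n\geq M$. Then $\Solve_\ell$ runs in time $Ln^\ell$, where $\log L\leq M^{O(\ell)}\log|\Sigma|$. A deterministic algorithm running in time $Ln^{O(\ell M)}$ finds an assignment of value at least $\sval_{m_\ell}(\Pi)-\eta_\ell$.
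\end{lemma}
\begin{proof}
Since $m_j\leq m_\ell\leq n$, every instance in the recursion has at most $T$ parts of size at most $n$. These instances are represented implicitly. To evaluate one of their payoffs, we look up at most $2^T$ background labels stored by the ancestor calls and evaluate one payoff of $\Pi$.

For $j=0$, Step 4 changes nothing and is skipped. For $0\leq j\leq\ell$ there are at most $(Tn)^{\ell-j}$ calls of order $j$. Each of them writes at most $T+1$ assignments of at most $(2Tn)^j$ labels. Its exhaustive search tries at most $|\Sigma|^{(2M)^\ell}$ assignments, on at most $M^T$ transversals each. As $T\leq M$, the first bound follows.

In the deterministic version, each call tries all of its at most $n^M$ samples $\sigma$, making deterministic recursive calls. It computes the value of each resulting assignment with at most $n^T$ payoff evaluations, and returns the best one. By induction, the proof of Theorem~\ref{thm:partite} bounds the average over $\sigma$ from below, and hence also the best value. The depth of the recursion is $\ell+1$, which gives the second bound.
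\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\subsection{The Associated Partite Instance}
Let $\Psi$ be an $(\ell,k)$-instance over $V$, and let $T\geq k$. We define a partite instance $\Pi$ of order $\ell$ with parts $\Omega_i=\{i\}\times V$ for $i\in[T]$.

For a face $F$, let $\supp(F)\subseteq V$ be the set of its second coordinates. Call $F$ \emph{proper} if $|\supp(F)|=|F|$, and in this case identify the subsets of $F$ with those of $\supp(F)$. For a face $F$ of size $k$ and an assignment $Y$, put
\[
Q_F(Y)=\begin{cases}P_{\supp(F)}(Y|_F)&\text{if $F$ is proper,}\\0&\text{otherwise.}\end{cases}
\]
The payoff of a transversal is the average of $Q_F$ over its subsets $F$ of size $k$. The parts have equal sizes, so $\val_\Pi(Y)=\E_F[Q_F(Y)]$ for a uniformly random face $F$ of size $k$.

The next two lemmas transfer assignments from $\Pi$ to $\Psi$, and from samples of $\Psi$ to samples of $\Pi$.

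\begin{lemma}\label{lem:down}
Let $Y$ be an assignment of $\Pi$, and let $c\colon V\to[T]$ be uniformly random. For $A\subseteq V$ write $A_c=\{(c(v),v):v\in A\}$. For $|A|\leq\ell$, put $X(A)=Y(A_c)$ if $c$ is injective on $A$, and give $A$ a fixed label otherwise. Then
\[
\E_c[\val_\Psi(X)]\geq\val_\Pi(Y)-\frac{k^2}{2T}.
\]
\end{lemma}
\begin{proof}
Let $W\in\binom{V}{k}$ be uniform. The map $c$ is injective on $W$ with probability at least $1-k^2/(2T)$. Given this event, $W_c$ is a uniformly random proper face of size $k$, and $P_W(X|_W)=Q_{W_c}(Y)$. Since $Q_F\geq0$ and $Q_F$ vanishes on improper faces, its average over the proper faces is at least $\val_\Pi(Y)$. The lemma follows because payoffs lie in $[0,1]$.
\end{proof}

For $k\leq s\leq n$, let $g(s)=\E_U[\val(\Psi[U])]$, where $U$ is a uniformly random $s$-subset of $V$.

\begin{lemma}\label{lem:up}
The function $g$ is non-increasing, and $g(n)=\val(\Psi)$. If $m\geq1$ and $M=Tm\leq n$, then
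\[
\sval_m(\Pi)\geq g(M)-\frac{k^2}{2T}-\frac{M^2}{2n}.
\]
\end{lemma}
\begin{proof}
Restricting an optimal assignment of $\Psi[U]$ to a uniformly random subset of $U$, of any fixed size at least $k$, preserves its value in expectation. This proves the first sentence.

An $m$-sample $\sigma$ of $\Pi$ chooses $M$ independent uniform elements of $V$, arranged in $T$ groups of size $m$. They are all distinct with probability at least $1-M^2/(2n)$, and given this event they form a uniformly random $M$-set $U$. In that case an optimal assignment $X$ of $\Psi[U]$ is also an assignment of $\Pi^\sigma$. Its value in $\Pi^\sigma$ is the average of $P_W(X|_W)$ over the $k$-sets $W\subseteq U$ that meet each group at most once. A uniformly random $k$-subset of $U$ violates this condition with probability at most
\[
\binom{k}{2}\frac{m-1}{Tm-1}\leq\frac{k^2}{2T}.
\]
Hence $\val(\Pi^\sigma)\geq\val(\Psi[U])-k^2/(2T)$ whenever the sampled elements are distinct. Averaging over $\sigma$ completes the proof.
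\end{proof}

\subsection{Completing the Proof}

\paragraph{Setting parameters.}
Take $T=\lceil3k^2/\eps\rceil$ and $\theta=\eps/(6T^{\ell+1})$ in Section~\ref{sec:partite}. Put $M=Tm_\ell$ and $s_0=\lceil2M^2/\eps\rceil$. By~\eqref{eq:bounds},
\[
\eta_\ell\leq\eps/3,\qquad M\leq s_0\leq(k\log|\Sigma|/\eps)^{O(\ell\cdot\ell!)}.
\]
We take $C=O(\ell^2\cdot\ell!)$ large enough that $D\geq s_0$ and that the running times below are as claimed. If $n<s_0$, the first item is vacuous and exhaustive search proves the second. So assume that $n\geq s_0$.

\paragraph{The expected values.}
Run $\Solve_\ell$ on $\Pi$, and convert its output into an assignment $X$ of $\Psi$ using Lemma~\ref{lem:down}. By Lemma~\ref{lem:down}, Theorem~\ref{thm:partite} and Lemma~\ref{lem:up},
\[
\E[\val_\Psi(X)]\geq g(M)-\frac{k^2}{T}-\eta_\ell-\frac{M^2}{2n}\geq g(M)-\frac\eps3-\frac\eps3-\frac\eps4\geq g(M)-\eps.
\]
Since $g$ is non-increasing, for all $M\leq s\leq n$ we obtain
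\[
\val(\Psi)\leq g(s)\leq g(M)\leq\E[\val_\Psi(X)]+\eps\leq\val(\Psi)+\eps.
\]
This proves both the bound on $g(s)$ in the first item and the guarantee of the algorithm.

\paragraph{The running time.}
A payoff of $\Pi$ can be evaluated with at most $2^T$ queries to $\Psi$, so the running times follow from Lemma~\ref{lem:time}. For the deterministic algorithm, we choose $c$ in Lemma~\ref{lem:down} by the method of conditional expectations. This takes time $(nT)^{O(k)}$, because $P_W(X|_W)$ depends on $c$ only through its restriction to $W$.

\paragraph{Concentration.}
Suppose that two $s$-sets $U,U'$ share $s-1$ elements. A fraction $1-k/s$ of the $k$-subsets of each lies in $U\cap U'$. Keeping an optimal assignment of one instance on $U\cap U'$ and extending it arbitrarily shows that $|\val(\Psi[U])-\val(\Psi[U'])|\leq k/s$. For $s\geq s_0$ we have
\[
\frac{\eps^2s}{2k^2}\geq\frac{\eps T^2}{k^2}\geq\frac9\eps.
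\]
By Fact~\ref{fact:azuma}, $|\val(\Psi[U])-g(s)|\leq\eps$ except with probability $2e^{-9/\eps}\leq\eps$. This completes the proof of Theorem~\ref{thm:main}. \qed

\section{CSPs over Johnson Graphs}

\subsection{Proof of Theorem~\ref{thm:johnson}}
Put $k=\ell+t\leq2\ell$. Each edge $\{A,B\}$ of $J(n,\ell,t)$ has $|A\cup B|=k$, and every $k$-set arises in this way from the same number of edges. Let $P_W$ be the fraction of satisfied edges among those with $A\cup B=W$, ignoring the labels of sets of size less than $\ell$. This presents $\Psi$ as an $(\ell,k)$-instance in which every assignment keeps its value. The first item now follows from Theorem~\ref{thm:main}.

For the second item, recall that a level-$D$ Sherali--Adams solution gives a distribution over the labelings of each set of at most $D$ vertices, and that these distributions agree under taking marginals. Its value is the average over the edges of the probability that the edge is satisfied.

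Let $D_0$ be the bound from Theorem~\ref{thm:main} and let $s=\min(n,D_0)$. Take $C$ large enough that $D\geq D_0^\ell$. For each $s$-set $U$, the solution contains a distribution over labelings of all of $\binom{U}{\ell}$. So the average probability of satisfaction among the edges inside $U$ is at most $\val(\Psi[U])$. A random edge inside a random $U$ is a uniformly random edge of the Johnson graph. The value of the solution is therefore at most $\E_U[\val(\Psi[U])]\leq\val(\Psi)+\eps$. \qed

\subsection{Proof of Theorem~\ref{thm:density}}
For the first item, put the empty relation on each missing edge. This multiplies the value of every assignment by $p$. Now apply Theorem~\ref{thm:johnson} with error $\eps p$.

For the second item, let $\Psi$ be an instance on a simple graph with vertex set $[h]$ and at least one edge. Put $w=\lceil(\ell(h+1))^{2\ell/\gamma}\rceil$ and $n=(h+1)w$. Split $[n]$ into blocks $V_0,\ldots,V_h$ of size $w$. For each edge $(u,v)$ of $\Psi$ and all
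\[
R\in\binom{V_0}{\ell-t},\qquad A\in\binom{V_u}{t},\qquad B\in\binom{V_v}{t},
\]
put the relation $\Phi_{uv}$ on the edge $(R\cup A,R\cup B)$ of $J(n,\ell,t)$. These edges are distinct. Call the resulting instance $\Psi'$.

Giving each set $R\cup A$ with $A\subseteq V_u$ the label of $u$ shows that $\val(\Psi')\geq\val(\Psi)$. Conversely, let $X'$ be an assignment of $\Psi'$. Choose $R$, and one set $A_u\in\binom{V_u}{t}$ for each $u$, independently and uniformly. Labeling $u$ by $X'(R\cup A_u)$ gives an assignment of $\Psi$ of expected value $\val_{\Psi'}(X')$. Hence $\val(\Psi')=\val(\Psi)$.

Finally, $\Psi'$ has at least $\binom{w}{\ell-t}\binom{w}{t}^2\geq(w/\ell)^{\ell+t}$ edges, while $J(n,\ell,t)$ has at most $n^{\ell+t}$. The density is therefore at least $(\ell(h+1))^{-2\ell}\geq n^{-\gamma}$. \qed

\section{Testing versus Estimation: Proof of Theorem~\ref{thm:testing}}
We express the distance to $\mathcal{P}$ as the value of a single instance. An assignment is a candidate member of $\mathcal{Q}$. It is rewarded for agreeing with $G$, provided that it passes the tester.

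Let $K=\lceil72k^2\ln(8/\eps)\rceil$, and let $s\geq K$ be the bound $D$ of Theorem~\ref{thm:main} for $(r,K)$-instances and error $\eps/4$. Then $s\leq(k\log|\Sigma|/\eps)^{C}$ for some $C$ depending only on $r$. If $n\leq s$, we inspect all of $G$ and output the exact distance. So assume that $n>s$.

\paragraph{The instance.}
For $X\colon\binom{[n]}{r}\to\Sigma$, let $\acc(X)$ be the acceptance probability of the tester. For a $K$-set $W$, let $\acc_W(X)$ be its acceptance probability when its $k$-set is chosen uniformly inside $W$. This depends only on $W$ and $X|_W$. Its mean over $W$ is $\acc(X)$, and it changes by at most $k/K$ when one element of $W$ is replaced. By Fact~\ref{fact:azuma}, every $X$ satisfies
\begin{equation}\label{eq:acc}
\Pr_W\big[|\acc_W(X)-\acc(X)|\geq1/6\big]\leq2e^{-K/(72k^2)}\leq\eps/4.
\end{equation}
Let $\dist_W$ denote distance measured on the $r$-subsets of $W$. Define an $(r,K)$-instance $\Psi$, which ignores the labels of smaller sets, by
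\[
P_W(X|_W)=\begin{cases}1-\dist_W(\pi\circ X,G)&\text{if }\acc_W(X)\geq1/2,\\0&\text{otherwise.}\end{cases}
\]

\paragraph{Its value.}
Write $\Delta=\dist(G,\mathcal{P})$. We claim that
\begin{equation}\label{eq:value}
1-\Delta-\eps/4\leq\val(\Psi)\leq1-\Delta+\gamma+\eps/4.
\end{equation}
For the lower bound, take $X\in\mathcal{Q}$ with $\dist(\pi\circ X,G)=\Delta$. Then $\acc(X)\geq2/3$, and~\eqref{eq:acc} gives $\val_\Psi(X)\geq1-\Delta-\eps/4$.

For the upper bound, let $X$ be arbitrary. If $\dist(X,\mathcal{Q})>\gamma$, then $\acc(X)\leq1/3$, and~\eqref{eq:acc} gives $\val_\Psi(X)\leq\eps/4$. Otherwise $\dist(\pi\circ X,\mathcal{P})\leq\gamma$, and the triangle inequality gives
\[
\val_\Psi(X)\leq1-\dist(\pi\circ X,G)\leq1-\Delta+\gamma.
\]

\paragraph{The estimator.}
Choose a uniformly random $s$-set $U$ and output $1-\val(\Psi[U])$. This number depends on $G$ only through the hypergraph induced on $U$. By Theorem~\ref{thm:main}, with probability at least $1-\eps/4$ we have $|\val(\Psi[U])-\val(\Psi)|\leq\eps/2$. In that case~\eqref{eq:value} shows that the output is within $\gamma+\eps$ of $\Delta$. \qed

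\end{document}
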